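# The one-dimensional self-repelling Brownian polymer has mean square displacement of order $t^{4/3}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tarrès, Tóth and Valkó bounded the mean square displacement of the stationary self-repelling Brownian polymer between $t^{5/4}$ (in the Laplace sense) and $t^{3/2}$, and conjectured the order $t^{4/3}$. We prove this conjecture at every time $t\ge1$, for interactions with a finite first moment and for the Dirac interaction. For every infrared exponent $\alpha\in(-1,1)$ we also prove their conjectured lower bound $t^{4/(3+\alpha)}$, in the Cesàro and Laplace senses.

## 1. Introduction

Let $b(x)=\int e^{ipx}\hat b(p)\,dp$, where $\hat b\ge0$ is even and has finite moments of all orders. Let $\omega$ be the centred stationary Gaussian field on $\mathbb R$ with covariance $b$, and let $\nu$ be its law. Almost surely $\omega$ is smooth, and it and its derivatives grow more slowly than any positive power. Let $B$ be an independent Brownian motion. The Brownian polymer [NRW, DR], in the stationary setting of [TTV], is the unique strong solution of
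$$
X_t=B_t+\int_0^t\zeta_s(X_s)\,ds,\qquad \zeta_t(x)=\omega(x)-\int_0^t b'(x-X_s)\,ds. \tag{1}
$$
Write
$$
E(t)=\mathbb E X_t^2,\qquad \bar E(t)=\frac1t\int_0^tE(s)\,ds,\qquad \hat E(\lambda)=\int_0^\infty e^{-\lambda t}E(t)\,dt,\qquad X_t^*=\sup_{s\le t}|X_s|.
$$

### Previous results

Suppose $\hat b(p)\asymp|p|^\alpha$ near $0$, with $-1<\alpha<1$. Tarrès, Tóth and Valkó [TTV, Theorem 3 and Lemma 1] proved that, for large $t$ and small $\lambda$,
$$
E(t)\le Ct^{(3-\alpha)/2},\qquad \hat E(\lambda)\ge c\lambda^{-1-(5-2\alpha+\alpha^2)/4}. \tag{2}
$$
Their Conjecture 2 states that $E(t)\asymp t^{4/(3+\alpha)}$. The self-repelling case is $\alpha=0$, where (2) gives the exponents $3/2$ and $5/4$.

Giles and Gräfner [GG] constructed the polymer for singular interactions, including $b=\delta$, and extended (2) to them in Laplace form. To my knowledge the exponents in (2) have not been improved.

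The exponent $2/3$ and the scaling limit are known for the lattice walk with bond repulsion [T, TW, KP, KMMP]. Those proofs use a spatial Markov property of the local time, which (1) lacks.

### New results

Our hypothesis in the self-repelling case is that, for some $\Lambda\in[1,\infty)$,
$$
\bar b:=\int b(x)\,dx\ge\Lambda^{-1},\qquad \int(1+|x|)\,|b(x)|\,dx\le\Lambda. \tag{H}
$$
This is the case $\alpha=0$ of [TTV], with a finite first moment added.

**Theorem 1.** Assume (H). There are $c,C>0$, depending only on $\Lambda$, such that for all $t\ge1$,
$$
c\,t^{4/3}\le \mathbb EX_t^2\le \mathbb E(X_t^*)^2\le C\,t^{4/3},\qquad \mathbb P\big(|X_t|\ge c\,t^{2/3}\big)\ge c .
$$

**Theorem 2.** Let $-1<\alpha<1$, and assume only that $\hat b(p)\ge c_0|p|^\alpha$ for $0<|p|\le p_0$, where $c_0,p_0>0$. There are $c,C>0$, depending only on $\alpha,c_0,p_0$, such that for $t,\ell\ge1$ and $0<\lambda\le1$,
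$$
\bar E(t)\ge c\,t^{4/(3+\alpha)},\qquad \hat E(\lambda)\ge c\,\lambda^{-1-4/(3+\alpha)},\qquad \mathbb P(X_t^*\le\ell)\le Ce^{-ct^2/\ell^{3+\alpha}} .
$$

The exponent $4/(3+\alpha)$ is strictly larger than $(5-2\alpha+\alpha^2)/4$ for every $\alpha\in(-1,1)$.

**Corollary 3.**

(a) Under (H), the processes $(T^{-2/3}X_{Tt})_{t\ge0}$, $T\ge1$, are tight in $C[0,\infty)$. Every limit point $\mathcal X$ satisfies $\mathbb E(\mathcal X_t-\mathcal X_s)^2\asymp|t-s|^{4/3}$.

(b) Under (H), $\log X_t^*/\log t\to2/3$ almost surely.

(c) The conclusions of Theorem 1 hold for the stationary polymer of [GG] with interaction $\bar b\,\delta$, for every $\bar b>0$.

We do not prove the conjectured upper bound for $\alpha\ne0$ or uniqueness of the scaling limit. We do not treat the initial profile $\omega\equiv0$.

### Method

The lower bounds come from testing stationarity against one band-limited linear functional.

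For the upper bound we construct an approximate corrector, in the spirit of [KV]. It is built from the scale function of a diffusion in a frozen potential, after *adding an independent copy of the potential and averaging over that copy*. The copy is suggested by the independent Brownian curves in the Ray–Knight description of [TW]. Gaussian integration by parts in the copy cancels the effect of the self-interaction, up to the gradient of a short-range term. The corrected coordinate is monotone, and this gives a sharp bound on its energy.

### Notation

Put $\tau_x\omega=\omega(x+\cdot)$ and $\eta_t=\tau_{X_t}\zeta_t$. The potential is
$$
V_t(x)=-\int_0^x\omega(y)\,dy+\int_0^tb(x-X_s)\,ds,\qquad\text{so that }\zeta_t=-V_t'.
$$
Norms $\|\cdot\|_p$ refer to the probability space. We write $\nabla$ for the skew-adjoint generator of the unitary group $h\mapsto h\circ\tau_x$ on $L^2(\nu)$.

## 2. Two preliminary facts

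The first lemma is the stationarity and Yaglom reversibility of [TTV]. We include a proof that does not need $b\in L^1$.

**Lemma 4.** The process $\eta$ is stationary with marginal $\nu$, and $X$ has stationary increments. For each $T>0$, the process $(-\eta_{T-s})_{s\le T}$ has the same law as $(\eta_s)_{s\le T}$.

*Proof.* Let $P$ be the law of $(\omega,X|_{[0,T]})$, and let $Q$ be the product of $\nu$ and Wiener measure. Regard $\zeta$ and $V$ as functions of $(\omega,X)$, and put $I=\int_0^T\zeta_s'(X_s)\,ds$. The drift is bounded along each continuous path. Girsanov's theorem and Itô's formula for $V_t(X_t)$ therefore give $P=LQ$, with
$$
\log L=V_0(0)-V_T(X_T)+b(0)T-\tfrac12I-\tfrac12\int_0^T\zeta_s(X_s)^2\,ds .
$$
Set $\check\omega=-\eta_T$ and $\check X_s=X_{T-s}-X_T$. The potential built from this pair is $\check V_s(x)=V_T(X_T)-V_{T-s}(X_T+x)$. Hence $\check\eta_s=-\eta_{T-s}$, $\check I=-I$ and $\check L=Le^{I}$.

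Under $Q$, conditionally on $X$, the variable $N=\int_0^T\omega'(X_s)\,ds$ is centred Gaussian, and
$$
I=N+\tfrac12\operatorname{Var}N,\qquad \operatorname{Cov}(N,\omega(x))=\zeta_T(x)-\omega(x).
$$
By the Cameron–Martin formula, $(\zeta_T,X)$ has law $Q$ under $e^{-I}Q$. The same then holds for $(\check\omega,\check X)$. Since $P=\check L\,e^{-I}Q$, the pair $(\check\omega,\check X)$ has law $P$ under $P$.

This proves the reversal statement and shows that $\eta_T\sim\nu$. Finally, $X_{T+\cdot}-X_T$ solves (1) with initial profile $\eta_T$ and noise $B_{T+\cdot}-B_T$. This gives stationarity. ∎

The second lemma is the standard forward–backward martingale estimate; compare [LZ, SVY].

**Lemma 5.** For $h\in\operatorname{Dom}\nabla$,
$$
\Big\|\int_0^t\nabla h(\eta_s)\,ds\Big\|_2\le2\sqrt t\,\|h\|_2 .
$$

*Proof.* Let $g$ be a polynomial in finitely many of the variables $\omega^{(k)}(x)$. Itô's formula gives
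$$
g(\eta_t)-g(\eta_0)=M+\int_0^t(\tfrac12\nabla^2g+\mathcal Ag)(\eta_s)\,ds,\qquad \|M\|_2=\sqrt t\,\|\nabla g\|_2,
$$
where $\mathcal Ag(\omega)=\omega(0)\nabla g(\omega)+\partial_\varepsilon g(\omega-\varepsilon b')|_{\varepsilon=0}$.

Apply this to $\omega\mapsto g(-\omega)$ and the reversed process of Lemma 4. We get
$$
g(\eta_0)-g(\eta_t)=\check M+\int_0^t(\tfrac12\nabla^2g-\mathcal Ag)(\eta_s)\,ds,\qquad \|\check M\|_2=\|M\|_2 .
$$
Adding the two identities gives $\|\int_0^t\nabla^2g(\eta_s)\,ds\|_2\le2\sqrt t\,\|\nabla g\|_2$.

These polynomials form a dense translation-invariant subspace. Their closure in the graph norm of $\nabla^2$ is invariant under $e^{s\nabla^2}$, which is an average of translations. So they form a core, and the bound extends to $\operatorname{Dom}\nabla^2$.

Now take $g=-\nabla(\varepsilon-\nabla^2)^{-1}h$. By the spectral theorem, $\|\nabla g\|_2\le\|h\|_2$, and $\nabla^2g\to\nabla h$ in $L^2$ as $\varepsilon\downarrow0$. ∎

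## 3. Lower bounds: proof of Theorem 2

Fix a smooth even function $\chi:\mathbb R\to[0,1]$, not identically zero, supported in $\{\frac14\le|p|\le1\}$. For $\ell\ge\ell_0:=\max(1,1/p_0)$, put
$$
k(x)=\int e^{ipx}\chi(\ell p)\hat b(p)\,dp,\qquad v=k(0).
$$
The hypothesis and the inequality $\cos y\ge1-y^2/2$ give
$$
v\ge c\,\ell^{-1-\alpha},\qquad k(x)\ge v\Big(1-\frac{x^2}{2\ell^2}\Big). \tag{3}
$$

Let $u$ be the real Schwartz function with $\int u(y)e^{-ipy}dy=\chi(\ell p)/(ip)$, so that $u*b'=k$. Put $W(\omega)=\int u(y)\omega(y)\,dy$. Both $W$ and $\nabla W$ are centred Gaussian, and
$$
\|W\|_2^2=\int \frac{\chi(\ell p)^2}{p^2}\hat b(p)\,dp\le16\ell^2v,\qquad \|\nabla W\|_2^2=\int\chi(\ell p)^2\hat b(p)\,dp\le v .
$$
Since $\eta_t(y)=\omega(X_t+y)+\int_0^tb'(X_s-X_t-y)\,ds$, we have the pathwise identity
$$
\int_0^tk(X_s-X_t)\,ds=W(\eta_t)-W(\tau_{X_t}\omega). \tag{4}
$$

**The confinement probability.** On $\{X_t^*\le\ell/2\}$, (3) and (4) give
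$$
\frac{tv}2\le|W(\eta_t)|+|W(\omega)|+\int_{-\ell}^{\ell}|\nabla W(\tau_x\omega)|\,dx .
$$
By Lemma 4, the right side has $L^p$ norm at most $C\sqrt p\,\ell\sqrt v$ for all $p\ge1$. Hence
$$
\mathbb P(X_t^*\le\ell/2)\le Ce^{-ct^2v/\ell^2}.
$$
With (3) and monotonicity in $\ell$, this proves the third claim.

**The displacement.** Let $M=\sup_{x\ne0}|W(\tau_x\omega)-W(\omega)|/|x|$. This is the ergodic maximal function of $\nabla W$, so $\|M\|_3\le C\|\nabla W\|_3\le C\sqrt v$.

Take expectations in (4). Using stationary increments and $\mathbb EW(\eta_t)=\mathbb EW(\omega)$, we obtain
$$
vt\Big(1-\frac{\bar E(t)}{2\ell^2}\Big)\le\mathbb E\big[M|X_t|\big]\le C\sqrt v\,\|X_t\|_{3/2}.
$$
Thus, for every $t>0$,
$$
\ell\ge\max\big(\ell_0,\bar E(t)^{1/2}\big)\quad\Longrightarrow\quad\|X_t\|_{3/2}\ge c\,t\,\ell^{-(1+\alpha)/2}. \tag{5}
$$

For $s\in[t/2,t]$ we have $\bar E(s)\le2\bar E(t)$. Apply (5) at these times with $\ell^2=\max(\ell_0^2,2\bar E(t))$, square, and integrate in $s$. This gives $\bar E(t)\ge ct^2\ell^{-1-\alpha}$.

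So either $\bar E(t)\ge ct^2$ or $\bar E(t)^{(3+\alpha)/2}\ge ct^2$. In both cases $\bar E(t)\ge ct^{4/(3+\alpha)}$ for $t\ge1$. Finally, $\hat E(\lambda)\ge e^{-1}\lambda^{-1}\bar E(1/\lambda)$. ∎

## 4. A monotone corrector

From now on we assume (H), and the constants $c,C$ depend only on $\Lambda$.

### 4.1 Gibbs measures

Fix a length $r\ge1$ and set
$$
\kappa=r^{-1/2},\qquad \theta=(2\Lambda)^{-1/2},\qquad w(y)=\kappa\sqrt{1+y^2}.
$$
Thus $w(y)\ge\kappa|y|$ and $|w'|\le\kappa\le1$.

Let $\tilde\omega\sim\nu$ be independent of $(\omega,B)$, and let $\tilde{\mathbb E}$ denote expectation over $\tilde\omega$ alone. Put $\tilde V(x)=-\int_0^x\tilde\omega$ and $U=V_0+\tilde V$. Then $\operatorname{Var}(U(x)-U(y))\le2\Lambda|x-y|$. Sudakov–Fernique comparison with Brownian motion and the Borell–TIS inequality give
$$
\mathbb P\Big(\sup_{|y|\le R}|U(y)|>z\sqrt R\Big)\le Ce^{-cz^2}\qquad(R,z>0). \tag{6}
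$$
The same bound holds for $V_0$ and $\tilde V$. In particular these potentials are almost surely $o(|y|)$. We work on this set of full measure. It is preserved by shifts, and also by the dynamics, because $V_t-V_0$ is bounded.

For $a\in\mathbb R$, define a probability density and its distribution function by
$$
\mu_a(y)=Z_a^{-1}e^{\theta(U(y)-w(y-a))},\qquad F_a(x)=\int_{-\infty}^x\mu_a(y)\,dy .
$$
Shifting both fields by $\tau_z$ turns $\mu_a(x)$ into $\mu_{a+z}(x+z)$. Since the law of $\tilde\omega$ is shift invariant,
$$
\big(\tilde{\mathbb E}\mu_a(x)\big)\circ\tau_z=\tilde{\mathbb E}\mu_{a+z}(x+z). \tag{7}
$$
The same rule applies to $F_a$, and to $J_a$ and $D_a$ below.

**Lemma 6.**

(i) For all $R\ge0$, we have $\mathbb E\int_{|y-a|\ge R}\mu_a(y)\,dy\le Ce^{-cR/r}$.

(ii) For each $p<\infty$ there is $K=K(p,r,\Lambda)$ such that $\|\mu_a(x)\|_p\le Ke^{-|x-a|/K}$.

*Proof.* By shift invariance we may take $a=0$. Let $\bar U(y)=\int_y^{y+1}U$. Jensen's inequality gives
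$$
\log Z_0\ge\theta\big(\bar U(y)-w(y)-1\big)\qquad\text{for every }y. \tag{8}
$$
Taking $y=0$ shows that $\mathbb EZ_0^{-1}\le C$.

(i) We may assume $R\ge r$. Apply (6) at the scales $2^nR$. Outside an event of probability at most $Ce^{-cR/r}$, we have $U(y)\le\kappa|y|/2$ for all $|y|\ge R$. In that case
$$
\int_{|y|\ge R}\mu_0\le Z_0^{-1}\frac4{\theta\kappa}e^{-\theta\kappa R/2}\le CZ_0^{-1}e^{-cR/r}.
$$
The last step uses $\kappa R=\kappa^{-1}(R/r)\ge\frac12(\kappa^{-1}+R/r)$. Now take expectations.

(ii) Average (8) at $y=x$ and $y=0$, with weights $1-s$ and $s$, where $0<s<1$. This gives
$$
\log\mu_0(x)\le\theta\big[U(x)-\bar U(x)+s(\bar U(x)-\bar U(0))-s\kappa|x|+2\big].
$$
The random part is centred Gaussian, with variance at most $C(1+s^2|x|)$. Hence
$$
\|\mu_0(x)\|_p\le\exp\{Cp(1+s^2|x|)-\theta s\kappa|x|\}.
$$
Take $s$ to be a small multiple of $\kappa/p$. ∎

### 4.2 The key identity

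Let $\beta(x)=\int_0^xb$ and $\gamma(x)=\int_{|x|}^\infty|b|$. The function $\beta$ is odd and bounded, and $\int\gamma=\int|x||b(x)|\,dx\le\Lambda$. Define
$$
J_a(x)=\iint_{z<x<y}\big[\beta(x-z)+\beta(y-x)-2\beta(y-z)\big]\mu_a(z)\mu_a(y)\,dz\,dy .
$$

**Lemma 7.** We have $|J_a|\le\gamma*\mu_a$, and
$$
J_a'(x)=\int b(y-x)\big(\mathbf 1_{y<x}-F_a(x)\big)\mu_a(y)\,dy-\mu_a(x)\int\beta(y-x)\mu_a(y)\,dy. \tag{9}
$$

*Proof.* For $z<x<y$,
$$
|\beta(y-z)-\beta(x-z)|\le\gamma(x-z),\qquad|\beta(y-z)-\beta(y-x)|\le\gamma(y-x).
$$
Integrating these inequalities gives the bound on $J_a$.

Differentiating the kernel in $x$ contributes
$$
(1-F_a(x))\int_{z<x}b(x-z)\mu_a(z)\,dz-F_a(x)\int_{y>x}b(y-x)\mu_a(y)\,dy .
$$
This is the first term in (9). The boundaries $z=x$ and $y=x$ contribute
$$
-\mu_a(x)\int_{y>x}\beta(y-x)\mu_a(y)\,dy+\mu_a(x)\int_{z<x}\beta(x-z)\mu_a(z)\,dz .
$$
Since $\beta$ is odd, this is the second term. ∎

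### 4.3 The corrector

Put $D_a(x)=\tilde{\mathbb E}F_a(x)-\mathbf 1_{a<x}$. Then
$$
|D_a(x)|\le\tilde{\mathbb E}\int_{|y-a|\ge|x-a|}\mu_a(y)\,dy\le1,
$$
so Lemma 6(i) gives
$$
\|D_a(x)\|_6\le Ce^{-c|x-a|/r}. \tag{10}
$$
Define four functions of $\omega$:
$$
\psi=\int D_a(0)\,da,\qquad m=\int\tilde{\mathbb E}\mu_a(0)\,da,
$$
$$
j=\int\tilde{\mathbb E}J_a(0)\,da,\qquad \rho=\int w'(-a)\,\tilde{\mathbb E}\mu_a(0)\,da .
$$

We have $\mu_a'=\theta(U'-w'(\cdot-a))\mu_a$ and $|J_a'|\le|b|*\mu_a+\Lambda\mu_a$. By Lemmas 6(ii) and 7, the $L^2$ norms of $\mu_a(x)$, $\mu_a'(x)$, $J_a(x)$ and $J_a'(x)$ are integrable functions of $x-a$. Together with (10), this shows that all four integrals converge absolutely in $L^2$. By (7) and Fubini's theorem, $m,j\in\operatorname{Dom}\nabla$, with
$$
\nabla m=\int\tilde{\mathbb E}\mu_a'(0)\,da,\qquad\nabla j=\int\tilde{\mathbb E}J_a'(0)\,da .
$$
Likewise $\psi(\tau_x\omega)=\int D_a(x)\,da$, and therefore
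$$
x+\psi(\tau_x\omega)-\psi(\omega)=\int_0^xm(\tau_y\omega)\,dy. \tag{11}
$$
Lemma 7 also gives $|j|\le\int\gamma(z)\,m\circ\tau_z\,dz$. In summary,
$$
\begin{gathered}
\nabla\psi=m-1,\qquad m\ge0,\qquad \mathbb Em=1,\\
\|\psi\|_2\le Cr,\qquad|\rho|\le\kappa m,\qquad\|j\|_2\le\Lambda\|m\|_2 .
\end{gathered}\tag{12}
$$

**Proposition 8.** Let $q=(\frac12-\frac1\theta)m+\theta j$. For each $t$, almost surely,
$$
X_t+\psi(\eta_t)-\psi(\eta_0)=\int_0^tm(\eta_s)\,dB_s+\int_0^t(\nabla q-\rho)(\eta_s)\,ds. \tag{13}
$$

*Proof.* Let $Z_a^t,\mu_a^t,F_a^t,J_a^t$ be built from $U_t=V_t+\tilde V$ in place of $U$. If a bounded function $\varepsilon h$ is added to the potential, then at $\varepsilon=0$,
$$
\partial_\varepsilon\mu_a(y)=\theta\mu_a(y)\Big(h(y)-\int h\mu_a\Big). \tag{14}
$$

As in (8), $\mu_a^t(x)\le\exp\{\theta(U_t(x)-\bar U_t(x)+1)\}$. For fixed $(\omega,B)$, the supremum of this bound over a compact set of $(t,x)$ has all $\tilde{\mathbb E}$-moments. So does the supremum of $|\tilde\omega|$ over a compact set. We may therefore differentiate under $\tilde{\mathbb E}$, and the adapted field $f_a(t,x)=\tilde{\mathbb E}F_a^t(x)$ is $C^1$ in $t$ and $C^2$ in $x$.

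Dropping the indices $a,t$ on the right, Itô's formula gives
$$
df_a(t,X_t)=\tilde{\mathbb E}\mu(X_t)\,dB_t+\tilde{\mathbb E}\big[\tfrac12\mu'-V_t'\mu+\partial_tF\big](X_t)\,dt .
$$
We compute the drift at $x=X_t$.

First, (14) with $h=b(\cdot-x)$ shows that $\partial_tF(x)$ is $\theta$ times the first term in (9).

Second, the formula for $\mu'$ gives
$$
-V_t'\mu=-\theta^{-1}\mu'+\tilde V'\mu-w'(\cdot-a)\mu .
$$

Third, $\operatorname{Cov}(\tilde V'(x),\tilde V(y))=\beta(y-x)+\beta(x)$, which is bounded in $y$. Differentiate the Cameron–Martin formula for a shift of $\tilde V$ in this direction. By (14),
$$
\tilde{\mathbb E}\big[\tilde V'(x)\mu(x)\big]=-\theta\,\tilde{\mathbb E}\Big[\mu(x)\int\beta(y-x)\mu(y)\,dy\Big].
$$
This is $\theta$ times the $\tilde{\mathbb E}$-expectation of the second term in (9). It may be used at $x=X_t$ because $(X,V)$ is independent of $\tilde\omega$.

Combining the three computations,
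$$
df_a(t,X_t)=\tilde{\mathbb E}\mu(X_t)\,dB_t+\tilde{\mathbb E}\Big[\big(\tfrac12-\tfrac1\theta\big)\mu'+\theta J'-w'(\cdot-a)\mu\Big](X_t)\,dt .
$$
Integrate in time and over $|a|\le n$, and let $n\to\infty$. By (7) and the substitution $a\mapsto a+X_s$, the two integrands converge to $m(\eta_s)$ and $(\nabla q-\rho)(\eta_s)$. They are dominated by the $L^2(\nu)$ function
$$
C\int\tilde{\mathbb E}\big(\mu_a+|\mu_a'|+|J_a'|\big)(0)\,da,
$$
evaluated at $\eta_s$. So both integrals converge in $L^2$.

Finally, $\int(f_a(t,X_t)-\mathbf 1_{a<0})\,da=X_t+\psi(\eta_t)$. Hence the left side converges to the left side of (13). ∎

### 4.4 The energy estimate

**Proposition 9.** $\|m\|_2^2\le C\sqrt r$.

*Proof.* By (1) and (13), $\psi(\eta_t)$ has a version satisfying
$$
d\psi(\eta_t)=(m-1)(\eta_t)\,dB_t+\big[(\nabla q-\rho)(\eta_t)-\eta_t(0)\big]dt .
$$
The coefficients are stationary and square integrable, and $\mathbb E\psi(\eta_t)^2$ is constant. Itô's formula therefore gives
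$$
0=\|m-1\|_2^2+2\,\mathbb E\big[\psi\,(\nabla q-\rho-\omega(0))\big].
$$
By skew-adjointness and (12),
$$
\mathbb E[\psi\nabla q]=-\mathbb E[(m-1)q]=\big(\tfrac1\theta-\tfrac12\big)\|m-1\|_2^2-\theta\,\mathbb E[(m-1)j].
$$
Hence
$$
\|m\|_2^2-1=\|m-1\|_2^2=\theta^2\,\mathbb E[(m-1)j]+\theta\,\mathbb E[\psi\rho]+\theta\,\mathbb E[\psi\,\omega(0)]. \tag{15}
$$

The first term on the right is at most $\theta^2\Lambda\|m\|_2^2=\frac12\|m\|_2^2$.

For the other two, write $\psi_x=\psi(\tau_x\omega)$ and $m_x=m(\tau_x\omega)$. By (11), the stationary integrable process $\frac12\psi_x|\psi_x|$ has the integrable derivative $|\psi_x|(m_x-1)$. This derivative must have mean zero. Thus
$$
|\mathbb E[\psi\rho]|\le\kappa\,\mathbb E[|\psi|m]=\kappa\,\mathbb E|\psi|\le C\sqrt r .
$$

For the last term, average over $[0,r]$ and integrate by parts:
$$
r\,\mathbb E[\psi\,\omega(0)]=-\mathbb E\int_0^rV_0'(x)\psi_x\,dx=\mathbb E\Big[-V_0(r)\psi_r+\int_0^rV_0(x)(m_x-1)\,dx\Big].
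$$
Since $m\ge0$, (11) gives $\int_0^r|m_x-1|\,dx\le2r+\psi_r-\psi_0$. By (6) and (12),
$$
r\,\big|\mathbb E[\psi\,\omega(0)]\big|\le\Big\|\sup_{[0,r]}|V_0|\Big\|_2\,\big(2r+3\|\psi\|_2\big)\le Cr^{3/2}.
$$
Inserting the three bounds in (15) proves the claim. ∎

## 5. The upper bound

Let $t\ge1$ and choose $r=t^{2/3}$. Then $\kappa t=r$, and Proposition 9 gives $\sqrt t\,\|m\|_2\le Cr$.

Apply Itô's isometry, Lemma 5 and (12) to (13). We obtain
$$
|X_t|\le G_0+\kappa\int_0^tm(\eta_s)\,ds,\qquad\|G_0\|_2\le Cr .
$$
Since $\mathbb Em=1$, this already proves $\mathbb E|X_t|\le Ct^{2/3}$. To bound the second moment, we express the remaining integral as an increment of free energy.

Put $m_b=\int b(z)\,m\circ\tau_z\,dz$. Then $m_b-\bar b\,m=\nabla h_0$, where
$$
h_0=\int b(z)\int_0^zm\circ\tau_y\,dy\,dz,\qquad\|h_0\|_2\le\Lambda\|m\|_2 .
$$
Another use of Lemma 5 gives
$$
|X_t|\le G+\Lambda\kappa|S|,\qquad\|G\|_2\le Cr,\qquad S=\int_0^t\big(m_b(\eta_s)-\bar b\big)\,ds. \tag{16}
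$$

### 5.1 The free energy

The variable $\log Z_0$ has all moments. This follows from (8), from the bound
$$
\log Z_0\le\theta\sup_y\big(U(y)-\kappa|y|/2\big)+\log\frac4{\theta\kappa},
$$
and from (6). For $h\in C_c^\infty(\mathbb R)$, define
$$
\mathcal F(\omega)=\theta^{-1}\big(\tilde{\mathbb E}\log Z_0-\mathbb E\log Z_0\big),\qquad\Psi_h(\omega)=\int h(a)\,\mathcal F(\tau_a\omega)\,da .
$$

**Lemma 10.** $\|\Psi_h\|_6\le Cr\,\|h\|_{L^2(\mathbb R)}$.

*Proof.* We use the rotation argument of Maurey and Pisier [P]. Let $\omega^\dagger$ be a further independent copy of $\omega$, and put $\omega_\sigma=\omega\cos\sigma+\omega^\dagger\sin\sigma$. For each $\sigma$, the fields $\omega_\sigma$ and $\dot\omega_\sigma=\partial_\sigma\omega_\sigma$ are independent with law $\nu$.

Evaluating $\mu_a$ and $D_a$ at $\omega_\sigma$, we have
$$
\partial_\sigma\mathcal F(\tau_a\omega_\sigma)=-\tilde{\mathbb E}\int\mu_a(y)\int_a^y\dot\omega_\sigma(z)\,dz\,dy=\int\dot\omega_\sigma(z)D_a(z)\,dz .
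$$
To justify the integrated form of this identity, first differentiate at fixed $\tilde\omega$, which is allowed because the potentials are $o(|y|)$. Then apply Fubini's theorem, using Lemma 6(i).

Put $\Theta(z)=\int h(a)D_a(z)\,da$. Given $\omega_\sigma$, the variable $\int\dot\omega_\sigma(z)\Theta(z)\,dz$ is centred Gaussian with variance at most $\Lambda\int\Theta^2$. Since $\mathbb E\Psi_h=0$, Jensen's and Minkowski's inequalities give
$$
\|\Psi_h\|_6\le\|\Psi_h(\omega^\dagger)-\Psi_h(\omega)\|_6\le C\Big(\int\|\Theta(z)\|_6^2\,dz\Big)^{1/2}.
$$
By (10), $\|\Theta(z)\|_6\le C(|h|*e^{-c|\cdot|/r})(z)$. Young's inequality completes the proof. ∎

Fix $\phi\in C_c^\infty$ with $0\le\phi\le1$ and $\phi=1$ on $[-2,2]$. For $R\ge r$, put $\phi_R=\phi(\cdot/R)$ and
$$
\Psi_R^*(\omega)=\sup_{|z|\le R}|\Psi_{\phi_R}(\tau_z\omega)| .
$$
Since $\partial_z\Psi_h(\tau_z\omega)=-\Psi_{h'}(\tau_z\omega)$, Lemma 10 gives
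$$
\|\Psi_R^*\|_6\le\|\Psi_{\phi_R}\|_6+2R\,\|\Psi_{\phi_R'}\|_6\le Cr\sqrt R. \tag{17}
$$

Along the dynamics, $\mathcal F(\tau_a\zeta_s)=\theta^{-1}\tilde{\mathbb E}\log Z_a^s-V_s(a)-\text{const}$. Therefore
$$
\partial_s\mathcal F(\tau_a\zeta_s)=\xi_{a-X_s}(\eta_s),\qquad\xi_a:=\int b(y)\,\tilde{\mathbb E}\mu_a(y)\,dy-b(a). \tag{18}
$$
By (7), $\int\xi_a\,da=m_b-\bar b$.

Let $e_R=\int_{|a|\ge R}|\xi_a|\,da$. The function $a\mapsto\mathbb E\mu_a(y)=\mathbb E\mu_0(y-a)$ is a probability density. Splitting the $y$-integral at $|y|=R/2$ and using Lemma 6(i), we get
$$
\mathbb Ee_R\le Ce^{-cR/r}+4\gamma(R/2). \tag{19}
$$

Multiply (18) by $\phi_R(a)$ and integrate over $a\in\mathbb R$ and $s\in[0,t]$. On $\{X_t^*\le R\}$ we have $\phi_R(a)=1$ whenever $|a-X_s|\le R$. Also $\zeta_t=\tau_{-X_t}\eta_t$. So on this event
$$
|S|\le H_R+N_R,\qquad H_R=\Psi_R^*(\eta_t)+\Psi_R^*(\omega),\qquad N_R=\int_0^te_R(\eta_s)\,ds. \tag{20}
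$$

### 5.2 A self-improving inequality

Let $R$ range over $r,2r,4r,\dots$. Partition the probability space into the events
$$
A_r=\{X_t^*\le r\},\qquad A_R=\{R/2<X_t^*\le R\}\quad(R>r).
$$
On $A_R$ we have $|X_t|\le R$. Hence (16) and (20) give
$$
|X_t|\le G+\Lambda\kappa H_R+\min(R,\Lambda\kappa N_R),
$$
and therefore
$$
X_t^2\le C\big(G^2+\kappa^2H_R^2+R\kappa N_R\big)\qquad\text{on }A_R .
$$

Put $\Sigma=r+\|X_t^*\|_2$, which is finite by (1) and stationarity. Chebyshev's inequality gives $\mathbb P(A_R)\le\min(1,2\Sigma/R)^2$. By Hölder's inequality, Lemma 4 and (17),
$$
\sum_R\kappa^2\,\mathbb E[H_R^2;A_R]\le Cr\sum_RR\,\min(1,2\Sigma/R)^{4/3}\le Cr\Sigma .
$$
Next use (19), the relation $\kappa t=r$, and the bound $R\gamma(R/2)\le4\int_{R/4}^{R/2}\gamma$. These give
$$
\sum_RR\kappa\,\mathbb EN_R\le Cr\sum_RR\big(e^{-cR/r}+\gamma(R/2)\big)\le Cr^2 .
$$
We have proved
$$
E(t)\le Ct^{4/3}+Ct^{2/3}\|X_t^*\|_2\qquad(t\ge1). \tag{21}
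$$

## 6. Conclusion of the proofs

**Proof of Theorem 1.** Let $Y_s=X_s-B_s=\int_0^s\eta_u(0)\,du$. This process has stationary increments.

We first bound $Y$ at short times, with constants depending only on $\Lambda$. For $\ell>0$,
$$
\omega(0)=\frac1\ell\int_0^\ell\omega(x)\,dx+\nabla h_\ell,\qquad h_\ell=-\int_0^\ell\Big(1-\frac x\ell\Big)\omega(x)\,dx .
$$
Lemma 5 gives $\|Y_s\|_2\le s\sqrt{\Lambda/\ell}+2\sqrt{\Lambda s\ell}$. Taking $\ell=\sqrt s$, we get
$$
\|Y_s\|_2\le3\sqrt\Lambda\,s^{3/4}\qquad(s>0). \tag{22}
$$
In particular, $K_T=\sup_{0<s\le T}s^{-2/3}\|Y_s\|_2$ is finite for every $T\ge1$.

For $t\le T$, dyadic chaining gives
$$
\Big\|\sup_{s\le t}|Y_s|\Big\|_2\le\sum_{n\ge0}2^{n/2}\,\|Y_{t2^{-n}}\|_2\le K_T\,t^{2/3}\sum_{n\ge0}2^{-n/6}.
$$
Thus $\|X_t^*\|_2\le C(1+K_T)t^{2/3}$ for $1\le t\le T$. Insert this in (21), and use (22) for times below $1$. We obtain
$$
K_T^2\le C(1+K_T).
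$$
So $K_T\le C$ for all $T$. Consequently,
$$
\mathbb E(Y_t-Y_s)^2\le C|t-s|^{4/3}\quad(s,t\ge0),\qquad\mathbb E(X_t^*)^2\le Ct^{4/3}\quad(t\ge1). \tag{23}
$$

For the lower bound, (H) gives
$$
2\pi\hat b(p)=\int b(x)\cos(px)\,dx\ge\Lambda^{-1}-\Lambda|p|.
$$
So Section 3 applies with $\alpha=0$ and with $c_0,p_0$ depending only on $\Lambda$. By (23), $\bar E(t)\le Ct^{4/3}$ for $t\ge1$. We may therefore take $\ell=Ct^{2/3}$ in (5), which gives
$$
\|X_t\|_2\ge\|X_t\|_{3/2}\ge ct^{2/3}.
$$
Finally, Hölder's inequality gives
$$
\mathbb E|X_t|^{3/2}\le\varepsilon^{3/2}t+\|X_t\|_2^{3/2}\,\mathbb P\big(|X_t|\ge\varepsilon t^{2/3}\big)^{1/4}.
$$
Choosing $\varepsilon$ small and using (23) proves the probability bound. ∎

**Proof of Corollary 3.**

(a) By (23) and Kolmogorov's criterion, the processes $T^{-2/3}Y_{T\cdot}$ are tight. The processes $T^{-2/3}B_{T\cdot}$ are tight and tend to $0$. For a limit point as $T\to\infty$, the upper bound follows from Fatou's lemma. The lower bound follows from stationary increments, the probability bound in Theorem 1, and the portmanteau theorem.

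(b) For small $\varepsilon>0$, Theorems 1 and 2 give
$$
\mathbb P\big(X_t^*>t^{2/3+\varepsilon}\big)\le Ct^{-2\varepsilon},\qquad\mathbb P\big(X_t^*\le t^{2/3-\varepsilon}\big)\le Ce^{-ct^{3\varepsilon}} .
$$
Apply the Borel–Cantelli lemma along $t=2^n$, and use the monotonicity of $X_t^*$.

(c) Let $\varrho$ be a positive definite Schwartz function of unit mass. Put $\varrho_\varepsilon=\varepsilon^{-1}\varrho(\cdot/\varepsilon)$ and $b_\varepsilon=\bar b\,\varrho_\varepsilon*\varrho_\varepsilon$. Giles and Gräfner [GG, §1.1] show that the annealed laws of (1) with interaction $b_\varepsilon$ converge weakly on $C[0,\infty)$ as $\varepsilon\to0$. The limit is, by definition, the stationary polymer with interaction $\bar b\,\delta$.

The functions $b_\varepsilon$, $0<\varepsilon\le1$, satisfy (H) with a common $\Lambda$. So Theorem 1 holds uniformly in $\varepsilon$, and its bounds pass to the limit as in (a). ∎
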